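\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{conv}[thrm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}H^n}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\begin{abstract}
We show that a complete quaternionic K\"ahler manifold of dimension at least eight, which is convex at infinity and whose curvature tends to that of the quaternionic hyperbolic space, is determined by its large scale geometry: every quasi-isometry between two such manifolds is at bounded distance from an isometry. We assume no rate of convergence and no compactification. This extends Pansu's rigidity theorem from the symmetric space to an infinite dimensional class of metrics, which contains all quaternionic K\"ahler fillings of quaternionic contact (qc) manifolds. We also show that the calibrated structure of a compact qc hypersurface in a hyper-K\"ahler manifold is determined by the quasisymmetry class of its Carnot--Carath\'eodory distance.
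\end{abstract}

\title[Quasi-isometric rigidity of quaternionic K\"ahler manifolds]
{Quasi-isometric rigidity of asymptotically hyperbolic quaternionic K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

The real and the complex hyperbolic spaces of dimension at least four have infinite dimensional families of complete Einstein deformations, parametrized by conformal and by CR structures on the sphere at infinity \cite{GL,Biq1}. These metrics are all bi-Lipschitz to the symmetric one, so the large scale geometry cannot tell them apart. The purpose of this paper is to prove that in the quaternionic case the large scale geometry determines the metric completely.

The quaternionic hyperbolic space $\HH$, $n\ge2$, also has many deformations. LeBrun \cite{LeB} found an infinite dimensional family of complete quaternionic K\"ahler metrics on $\R^{4n}$, and Biquard \cite{Biq1} introduced quaternionic contact (qc) structures to describe their boundaries. Each real analytic qc structure, integrable if the dimension is seven, bounds a quaternionic K\"ahler collar \cite{Biq1,D}. Those near the standard sphere bound complete metrics on the ball \cite{Biq2}.

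At the same time, qc geometry is far more rigid than CR geometry. Ivanov, Minchev and Vassilev showed that the qc hypersurfaces of the flat quaternion space are quadrics \cite{IMV1}, and that a compact qc hypersurface of a hyper-K\"ahler manifold is either totally umbilical or locally modelled on the 3-Sasakian sphere \cite{IMV2}. The strongest statement of this kind is Pansu's sharpening \cite{P} of Mostow's theorem \cite{Mo}: every quasi-isometry of $\HH$ is at bounded distance from an isometry. One may ask whether this is a property of the symmetric space or of quaternionic K\"ahler geometry. We show that it is shared by all the metrics above, and by a class defined without reference to any boundary.

We normalize a quaternionic K\"ahler metric in dimension $4n\ge8$ by $Ric=-4(n+2)g$. Its curvature is then $R=R_0+W$, where $R_0$ is the curvature tensor of $\HH$ and $W$ is of hyper-K\"ahler type, see Section \ref{ss:qk}.

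\begin{dfn}\label{d:end}
An \emph{asymptotically hyperbolic quaternionic K\"ahler end} is a manifold $E=[0,\infty)\times M$, with $M$ closed and connected, carrying a quaternionic K\"ahler metric $g=dr^2+g_r$ such that
\begin{enumerate}[i)]
\item $\Hess r\ge0$ for all large $r$;
\item $|W|\to0$ uniformly as $r\to\infty$.
\end{enumerate}
A complete non-compact quaternionic K\"ahler manifold is \emph{asymptotically hyperbolic} if, outside a compact set, it is a finite disjoint union of such ends.
\end{dfn}

Condition i) holds, for example, for the distance from a point in a Hadamard manifold. Both conditions hold for every quaternionic K\"ahler metric with a compact qc conformal infinity. Our main result is the following.

\begin{thrm}\label{t:main1}
Let $X$ and $X'$ be complete asymptotically hyperbolic quaternionic K\"ahler manifolds of dimension $4n\ge8$. Every quasi-isometry $X\to X'$ is at bounded distance from a unique isometry $X\to X'$.
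\end{thrm}

No group action is involved. Nothing is assumed about the topology of the two manifolds, or about their curvature on a compact set. In particular, the quasi-isometry group of $X$ is its isometry group, and non-isometric metrics of LeBrun's family are never quasi-isometric. The theorem fails in dimension four, where Pedersen's self-dual Einstein metrics on the ball \cite{Pe} are bi-Lipschitz to the hyperbolic metric.

Theorem \ref{t:main1} is deduced from a statement about ends, which need not be contained in complete manifolds.

\begin{thrm}\label{t:main2}
Let $f:E\to E'$ be a quasi-isometry between asymptotically hyperbolic quaternionic K\"ahler ends of dimension $4n\ge8$. There is an isometry from a neighborhood of infinity in $E$ onto a neighborhood of infinity in $E'$ which is at bounded distance from $f$. Any two such isometries agree near infinity.
\end{thrm}

For qc manifolds, equipped with their Carnot--Carath\'eodory distances, we obtain the next result.

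\begin{thrm}\label{t:main3}
Let $M$ and $M'$ be compact qc manifolds of dimension $4n-1\ge7$.
\begin{enumerate}[a)]
\item Suppose that they are the conformal infinities of quaternionic K\"ahler metrics. These metrics are isometric near infinity if and only if there is a quasisymmetric homeomorphism $M\to M'$.
\item Suppose that they are qc hypersurfaces of hyper-K\"ahler manifolds. Their calibrated qc structures are qc-homothetic if and only if there is a quasisymmetric homeomorphism $M\to M'$.
\end{enumerate}
\end{thrm}

The closest earlier results are Pansu's theorem and a theorem of Bamler \cite[Corollary 1.3]{Ba}. The latter says that an Einstein metric on $\HH$ with the same Einstein constant, which is $(1+\varepsilon)$-bi-Lipschitz to the symmetric metric, is isometric to it. For real analytic conformal infinities one could also try to argue on the boundary, combining the differentiability theorem of \cite{MM}, the regularity theory of 1-quasiconformal maps \cite{CCLO,CM} and the uniqueness theorem of \cite{Biq1}. Definition \ref{d:end} provides no smooth boundary on which to do this, and our proof takes place in the interior. It uses condition ii) for both manifolds. We do not know whether it can be dropped for one of them.

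The proof has three steps. First, Pansu's theorem, applied to limits at infinity, replaces $f$ by a map $\varphi$ for which $\varphi^*g'-g$ tends to zero, at no particular rate. Second, Bamler's estimate for the Einstein operator of $\HH$ improves this to the rate $e^{-(4n+2)r}$. Third, we show that two quaternionic K\"ahler metrics which are this close are isometric near infinity. For this we compare them along radial geodesics. The difference $\psi$ of their curvatures then satisfies the Bianchi identity up to a small error, and the error is controlled by $\psi$ through an ordinary differential equation. Such a coupling was used by Biquard \cite{Biq3} for unique continuation of Einstein metrics. The key point here is that the stress-energy tensor of a curvature tensor of hyper-K\"ahler type is non-negative. One integration by parts, of the kind used in \cite{Pr,DX}, then gives $\psi=0$.

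\begin{conv}
We use the following notation.
\begin{enumerate}[a)]
\item Manifolds are smooth and connected, $n\ge2$, and $Q=4n+2\ge10$.
\item For an end $E$ we write $E_\rho=\{r\ge\rho\}$. A statement holds \emph{far out} if it holds on some $E_\rho$.
\item A map $f$ is a $\Lambda$-quasi-isometry if its image is $\Lambda$-dense and
$\Lambda^{-1}d(x,y)-\Lambda\le d(f(x),f(y))\le\Lambda d(x,y)+\Lambda$. It need not be continuous. Ends carry their length metrics.
\item The constants $C$ may depend on the manifolds and on $f$, but not on the point.
\item $R=[\nabla,\nabla]-\nabla_{[.,.]}$, and $e_1,\dots,e_{4n}$ is a local orthonormal frame.
\end{enumerate}
\end{conv}

\section{Preliminaries}

\subsection{Quaternionic K\"ahler manifolds}\label{ss:qk}
We recall what we need from \cite{Sa} and \cite[Chapter 14]{Be}. A metric in dimension $4n\ge8$ is quaternionic K\"ahler if its holonomy lies in $K=Sp(n)Sp(1)$. It has a parallel bundle $\mathcal Q$ of endomorphisms, locally spanned by a quaternionic triple $J_1,J_2,J_3$. It is Einstein, hence real analytic. In our normalization the sectional curvatures of $\HH$ fill the interval $[-4,-1]$.

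Let $\fg=\mathfrak{sp}(n,1)=\fk\oplus\fp$ be the Cartan decomposition, with $\fp=\R^{4n}$. We give $\fg$ the $K$-invariant inner product defined by the Killing form and the Cartan involution, scaled to be standard on $\fp$. For a unit vector $e\in\fp$ the operator $\operatorname{ad}e$ is symmetric, with eigenvalues $0,\pm1,\pm2$.

Let $\mathcal W\subset\Lambda^2\fp^*\otimes\mathfrak{sp}(n)$ be the space of algebraic curvature tensors with values in $\mathfrak{sp}(n)$. Each $\psi\in\mathcal W$ is Ricci flat and satisfies
\begin{equation}\label{e:Jinv}
\psi(J_su,J_sv)=\psi(u,v),\qquad s=1,2,3.
\end{equation}
Alekseevskii's decomposition is $R=R_0+W$, where $R_0(u,v)=-[u,v]$ and $W$ takes values in $\mathcal W$. Since $R_0$ is parallel, $\nabla W$ satisfies the second Bianchi identity. Moreover,
\begin{equation}\label{e:RJ}
\sum_iR(e_i,J_se_i)=8nJ_s.
\end{equation}
For $W=0$ the operator $A\mapsto\sum_iR(e_i,Ae_i)$ on skew-symmetric endomorphisms has two further eigenvalues, namely $8$ on $\mathfrak{sp}(n)$ and $0$ on the orthogonal complement of $\fk$. Since $n\ge2$, the bundle $\mathcal Q$ is the eigenbundle of an isolated eigenvalue of this operator whenever $W$ is small.

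Let $P$ be the principal $K$-bundle of adapted frames, $\vartheta$ its $\fp$-valued soldering form and $\omega$ the Levi-Civita connection form. The $\fg$-valued form $\varpi=\vartheta+\omega$ is a parallelism, which we use to define a metric on $P$. Regarding $W$ as a function $P\to\mathcal W$, the structure equations read
\begin{equation}\label{e:str}
d\varpi(Y,Z)+[\varpi(Y),\varpi(Z)]=W(\vartheta(Y),\vartheta(Z)).
\end{equation}

\subsection{Asymptotically hyperbolic ends}

\begin{lemma}\label{l:end}
Let $E$ be an asymptotically hyperbolic quaternionic K\"ahler end. As $r\to\infty$ we have:
\begin{enumerate}[i)]
\item $\Hess r-\big(g-dr^2+\sum_s(dr\circ J_s)^2\big)\to0$, and in particular $\Delta r\to Q$;
\item the injectivity radius tends to infinity and $\nabla^jW\to0$ for all $j$.
\end{enumerate}
If $r(x_j)\to\infty$, then $(E,x_j)$ converges smoothly to $(\HH,o)$. Along a subsequence, $r-r(x_j)$ converges locally uniformly to a function $b$ such that $e^{-Qb}$ is harmonic.
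\end{lemma}

\begin{proof}
Let $U$ be the shape operator of the level sets of $r$. Let $U_0$ be the operator on $(\nabla r)^\perp$ equal to $2$ on the span of the $J_s\nabla r$ and to $1$ on its complement. It is parallel along radial geodesics, and the Riccati equation is $U'+U^2=U_0^2+O(|W|)$. Far out $U+U_0\ge1$, so $|U-U_0|'\le-|U-U_0|+C|W|$. This proves i).

Choose $r_0$ so that on $E_{r_0}$ the curvature is negative and $\Hess r\ge\frac12(g-dr^2)$. Fix $R>0$, and suppose that $\gamma$ is a geodesic loop of length $\ell\le R$ based at a point $x$ with $r(x)>r_0+R$. Move the base point down its radial geodesic to the level $r_0+R$. Loops of length at most $R$ at these points lie in $E_{r_0}$ and have no conjugate points. So $\gamma$ deforms as a geodesic loop as long as its length does not increase. With $y=(r\circ\gamma)'$, the first variation formula gives $d\ell/dr=y(\ell)-y(0)$. The function $y$ has a zero and satisfies $y'\ge\frac12(1-y^2)$, hence $d\ell/dr\ge\tanh(\ell/4)$. We thus reach a geodesic loop based on the compact level $r_0+R$, whose length tends to zero as $r(x)\to\infty$. This is impossible, so the injectivity radius tends to infinity.

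Einstein metrics with bounded curvature and injectivity radius bounded below subconverge smoothly. Each limit of $(E,x_j)$ is complete, has infinite injectivity radius and has $W=0$, so it is $\HH$. This also gives $\nabla^jW\to0$. By i) the functions $r-r(x_j)$ subconverge in $C^1_{loc}$ to a function $b$ with $|\nabla b|=1$ and $\Delta b=Q$. Therefore $\Delta e^{-Qb}=0$.
\end{proof}

\subsection{Two properties of the quaternionic hyperbolic space}
We use two known theorems. Both fail for the real and the complex hyperbolic spaces of dimension at least four.

\begin{thrm}[Pansu \cite{P}]\label{t:pansu}
Every $\Lambda$-quasi-isometry of $\HH$, $n\ge2$, is within distance $D=D(n,\Lambda)$ of an isometry.
\end{thrm}

The uniformity of $D$ follows from the Morse lemma, since the two maps have the same boundary values. We also use the elementary fact that two isometries of $\HH$ at bounded distance from each other are equal.

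The Einstein operator on symmetric 2-tensors is $L=\nabla^*\nabla-2\mathring R$.

\begin{thrm}[Bamler {\cite[Theorem 1.7, Corollary 1.10 and Section 5]{Ba}}]\label{t:bamler}
On $\HH$, $n\ge2$, the $L^1$ norm of the heat kernel of $L$ with pole $o$ decays exponentially as $t\to\infty$. Consequently its time integral $G$ is a $K$-equivariant fundamental solution of $L$, and $|G|$ is integrable on $\HH$.
\end{thrm}

\section{The asymptotic isometry defined by a quasi-isometry}

In this section $f:(E,g)\to(E',g')$ is a quasi-isometry as in Theorem \ref{t:main2}. We first replace it by a smooth map in the Bianchi gauge. Let $\beta(k)=\delta k+\frac12d\tr k$ be the Bianchi operator of $g$.

\begin{lemma}\label{l:phi}
There is a smooth immersion $\varphi:E_\rho\to E'$, at bounded distance from $f$, such that $k=\varphi^*g'-g$ tends to zero at infinity with all its derivatives and satisfies
\begin{equation}\label{e:einstein}
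Lk=A_2*\nabla^2k+A_1*\nabla k.
\end{equation}
Here $*$ denotes a contraction, and the tensors $A_1,A_2$ tend to zero at infinity with all their derivatives.
\end{lemma}

\begin{proof}
Let $x_j$ tend to infinity in $E$. Then $f(x_j)$ tends to infinity in $E'$, and both $(E,x_j)$ and $(E',f(x_j))$ converge to $(\HH,o)$. Read $f$ in the charts which realize this convergence. By a diagonal argument, a subsequence converges pointwise on a net of $\HH$. The limit defines a quasi-isometry of $\HH$ whose constant depends only on that of $f$. We apply Theorem \ref{t:pansu} and carry the resulting isometry back by the charts.

Since the sequence was arbitrary, we obtain a constant $D$ and, for $x$ far out, smooth maps $\varphi_x:B(x,R_x)\to E'$ with $R_x\to\infty$, such that
\[
d(\varphi_x,f)\le D,\qquad \|\varphi_x^*g'-g\|_{C^m(B(x,R))}\to0\quad\text{as } r(x)\to\infty,
\]
for all fixed $m$ and $R$. If $x$ and $y$ tend to infinity with $d(x,y)\le10$, then $\varphi_x$ and $\varphi_y$ subconverge smoothly, in the same charts, to two isometries of $\HH$ at distance at most $2D$. These isometries are equal. Hence the $C^m$ distance between $\varphi_x$ and $\varphi_y$ on $B(x,10)$ tends to zero.

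Take a maximal 1-separated set $\{x_i\}$ far out, and a partition of unity $\chi_i$ with uniformly bounded derivatives subordinate to the balls $B(x_i,2)$. Let $\varphi_0(x)$ be the Riemannian center of mass of the points $\varphi_{x_i}(x)$ with the weights $\chi_i(x)$. The center of mass is a smooth function of the points and the weights, so the $C^m$ distance between $\varphi_0$ and $\varphi_{x_i}$ on $B(x_i,2)$ tends to zero. Thus $\varphi_0$ is at bounded distance from $f$, and $\varphi_0^*g'-g$ tends to zero with all derivatives.

Next we fix the gauge. Let $\chi$ be a cut-off function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put
\[
g_\tau=g+\chi(r-\tau)(\varphi_0^*g'-g).
\]
As $\tau\to\infty$ these metrics converge to $g$ in $C^m(E)$ for every $m$. Let $C_0^{m,\alpha}$ be the space of sections whose $C^{m,\alpha}$ norms on unit balls are bounded and tend to zero at infinity. For small vector fields $V\in C^{3,\alpha}_0$ vanishing on $\partial E$, consider
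\[
F_\tau(V)=\beta\big((\exp V)^*g_\tau-g\big)\in C_0^{1,\alpha}.
\]
As $\tau\to\infty$, the maps $F_\tau$ converge in $C^1$ near $V=0$ to the map defined by $g$. The latter vanishes at $0$, with derivative
\[
V\mapsto\beta(\mathcal L_Vg)=\nabla^*\nabla V-Ric(V)=\nabla^*\nabla V+4(n+2)V.
\]
Since $E$ has bounded geometry and compact boundary, this derivative is an isomorphism, by the maximum principle for $|V|$ and the Schauder estimates. The inverse function theorem gives a small solution of $F_\tau(V)=0$ for large $\tau$.

Far out set $\varphi=\varphi_0\circ\exp V$. Then $k=\varphi^*g'-g$ tends to zero in $C^{2,\alpha}$ and $\beta(k)=0$. This equation says that $\varphi$ is harmonic, so $\varphi$ is smooth. The linearization of $Ric+4(n+2)g$ is $\frac12L-\delta^*\beta$, and the remainder has the form $k*\nabla^2k+\nabla k*\nabla k$ with coefficients depending smoothly on $k$. Both metrics are Einstein with the same constant, which gives \eqref{e:einstein}. Elliptic regularity shows that all derivatives of $k$, and hence of $A_1$ and $A_2$, tend to zero.
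\end{proof}

The curvature of $E$ may approach that of the model arbitrarily slowly. Nevertheless, the difference of the two metrics decays at a definite rate.

\begin{prop}\label{p:decay}
The tensor $k$ of Lemma \ref{l:phi} satisfies $|\nabla^jk|\le C_je^{-Qr}$ far out, for every $j\ge0$.
\end{prop}

\begin{proof}
We begin with a mean value inequality on $\HH$. Let $Lh=0$ on $B(o,R)$, and let $\chi$ be a radial cut-off function equal to $1$ on $B(o,R-2)$ and supported in $B(o,R-1)$. Pairing $h$ with $L(\chi G)$ gives
\[
|h(o)|\le C\int_{B(o,R-1)\setminus B(o,R-2)}\big(|G|+|\nabla G|\big)|h|,
\]
with $C$ independent of $R\ge3$. The function $|G|+|\nabla G|$ is radial. It is integrable near infinity by Theorem \ref{t:bamler} and interior estimates. We can therefore fix a large $R$ and a continuous positive function $\kappa$ on $[0,R]$ such that
\begin{equation}\label{e:mv0}
\int_{B(o,R)}\kappa(d(o,y))\,dy\le\frac14,\qquad |h(o)|\le\frac12\int_{B(o,R)}\kappa(d(o,y))|h(y)|\,dy
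\end{equation}
for all solutions of $Lh=0$ on $B(o,R)$.

For a function $u$ on $E$ and $x$ far out, let
\[
\mathcal Tu(x)=\int_{B(x,R)}\kappa(d(x,y))u(y)\,dy.
\]
We claim that, on some $E_{r_1}$,
\begin{equation}\label{e:mv}
|k|\le\mathcal T|k|,\qquad \mathcal T1\le\tfrac12,\qquad \mathcal T(e^{-Qr})\le\tfrac12e^{-Qr}.
\end{equation}
Suppose that the first inequality fails at points $x_j$ tending to infinity. Since $\kappa>0$, the tensors $h_j=k/|k(x_j)|$ are bounded in $L^1(B(x_j,R))$. They solve the linear system \eqref{e:einstein}, whose coefficients converge smoothly to those of $Lh=0$ on $\HH$. By interior estimates a subsequence converges smoothly in $B(o,R)$ to a solution $h$. It has $|h(o)|=1$ and, by Fatou's lemma, $\int\kappa|h|\le1$. This contradicts \eqref{e:mv0}. The other two inequalities follow from Lemma \ref{l:end} and \eqref{e:mv0}, because the average of the harmonic function $e^{-Qb}$ over each sphere centered at $o$ is $e^{-Qb(o)}=1$.

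Choose $A$ so that $|k|\le Ae^{-Qr}$ for $r_1-R\le r\le r_1$. The function $u=\max(|k|-Ae^{-Qr},0)$ is bounded on $E_{r_1-R}$ and vanishes for $r\le r_1$. By \eqref{e:mv} it satisfies $u\le\mathcal Tu\le\frac12\sup u$ on $E_{r_1}$. Hence $u=0$. The bounds on the derivatives follow from interior estimates for \eqref{e:einstein}.
\end{proof}

\section{The system of equations for the difference of two metrics}

We now prove our main technical result.

\begin{prop}\label{p:rigid}
Let $(E,g)$ be an asymptotically hyperbolic quaternionic K\"ahler end. Let $\hat g$ be a quaternionic K\"ahler metric defined far out, with the same normalization, such that $|\nabla^j(\hat g-g)|\le C_je^{-Qr}$ for all $j$. Then there is a map $\Psi_0$, defined far out, with $\Psi_0^*\hat g=g$ and $d(\Psi_0(x),x)\le Ce^{-Qr(x)}$.
\end{prop}

\subsection{The radial gauge}
We mark the objects associated with $\hat g$ by a hat. By the remark after \eqref{e:RJ}, the bundles $\mathcal Q$ and $\hat{\mathcal Q}$ differ by $O(e^{-Qr})$ with all derivatives. Far out, the $K$-structure $\hat P$ therefore consists of the frames $p\exp\xi(p)$, $p\in P$, for a unique small equivariant function $\xi:P\to\fk^\perp\subset\mathfrak{gl}(4n,\R)$. This function is $O(e^{-Qr})$ with all derivatives. We use it to identify $\hat P$ with $P$. Then $P$ carries two parallelisms satisfying \eqref{e:str}, and
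\begin{equation}\label{e:close}
|\hat\varpi-\varpi|+|\hat W-W|\le Ce^{-Qr},\qquad |\hat W|+|\hat\nabla\hat W|\to0.
\end{equation}

Fix a unit vector $e\in\fp$, with stabilizer $K_0\subset K$. Let $\Phi_t$ and $\hat\Phi_t$ be the flows of the vector fields $B=\varpi^{-1}(e)$ and $\hat B=\hat\varpi^{-1}(e)$. They transport frames along geodesics and commute with $K_0$. For $Y\in TP$, equation \eqref{e:str} shows that $y(t)=\varpi(d\Phi_tY)$ solves
\begin{equation}\label{e:jacobi}
y'=-[e,y]+W(e,y_\fp),
\end{equation}
and the same holds with hats. Put $\lambda=2.1$. Far out, the solutions of these equations grow at most by the factor $e^{\lambda|t|}$, in both directions of time.

For a large $\rho_0$ let
\[
\Sigma=\{p\in P:\ r(p)\ge\rho_0,\ p(e)=\nabla r\}.
\]
This is a principal $K_0$-bundle over $E_{\rho_0}$. It is preserved by $\Phi_t$ for $t\ge0$, and $r\circ\Phi_t=r+t$ on it.

\begin{lemma}\label{l:wave}
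If $\rho_0$ is large, the maps $\Omega_t=\hat\Phi_{-t}\circ\Phi_t$ converge on $\Sigma$, as $t\to\infty$, to a $K_0$-equivariant $C^1$ map $\Omega:\Sigma\to P$ with $d(\Omega(p),p)\le Ce^{-Qr(p)}$. The quantities
\[
a=\Omega^*\hat\varpi-\varpi|_\Sigma,\qquad \psi=\hat W\circ\Omega-W|_\Sigma
\]
satisfy $|\psi|\le Ce^{-Qr}$ and
\begin{equation}\label{e:transport}
|a|(p)\le C\int_0^\infty e^{2\lambda s}|\psi|(\Phi_sp)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_t\Omega_t(p)=d\hat\Phi_{-t}\big((B-\hat B)(\Phi_tp)\big)$. As long as the orbits of $\hat B$ involved stay in $\{r\ge\rho_0-1\}$, this vector has length at most $Ce^{\lambda t}e^{-Q(r(p)+t)}$. Hence
\begin{equation}\label{e:disp}
d(\Omega_t(p),p)\le Ce^{-Qr(p)},
\end{equation}
with $C$ independent of $t$ and $\rho_0$. The orbit from $\Omega_t(p)$ to $\Phi_tp$ consists of the points
\[
q_s=\hat\Phi_s\Omega_t(p)=\Omega_{t-s}(\Phi_sp),\qquad 0\le s\le t.
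\]
By \eqref{e:disp} they lie in $\{r\ge\rho_0-\frac12\}$ if $\rho_0$ is large. By continuity in $t$, the maps $\Omega_t$ are defined and satisfy \eqref{e:disp} for all $t\ge0$, and they converge uniformly to an equivariant map $\Omega$. Since $d\hat W$ is bounded, \eqref{e:close} and \eqref{e:disp} give
\begin{equation}\label{e:source}
|\hat W(q_s)-W(\Phi_sp)|\le Ce^{-Q(r(p)+s)},
\end{equation}
and in the limit $|\psi|\le Ce^{-Qr}$.

For $Y\in T_p\Sigma$ put $y(s)=\varpi(d\Phi_sY)$ and $z(s)=\hat\varpi(d\hat\Phi_s\,d\Omega_tY)-y(s)$. Subtracting the two versions of \eqref{e:jacobi}, we get
\[
z'=-[e,z]+\hat W(q_s)(e,z_\fp)+\big(\hat W(q_s)-W(\Phi_sp)\big)(e,y_\fp),\qquad z(t)=(\hat\varpi-\varpi)(d\Phi_tY).
\]
Let $N_t(s)$ be the solution operator of the homogeneous equation from time $s$ back to time $0$, so that $|N_t(s)|\le e^{\lambda s}$. Then
\[
(\Omega_t^*\hat\varpi-\varpi)(Y)=z(0)=N_t(t)z(t)-\int_0^tN_t(s)\big(\hat W(q_s)-W(\Phi_sp)\big)(e,y_\fp(s))\,ds.
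\]
The first term on the right is $O(e^{(2\lambda-Q)t})|Y|$. By \eqref{e:source} the integrand is bounded by $Ce^{(2\lambda-Q)s}|Y|$. As $t\to\infty$ the points $q_s$ converge to $\Omega(\Phi_sp)$, uniformly for $s$ in bounded intervals, and so the operators $N_t(s)$ converge as well. Since $Q>2\lambda$, the forms $\Omega_t^*\hat\varpi$ converge locally uniformly. Thus $\Omega$ is $C^1$, and the limit of the last formula gives \eqref{e:transport}.
\end{proof}

By equivariance, $\psi$ is a $C^1$ section of the bundle $P\times_K\mathcal W$ over $E_{\rho_0}$, and $|a|$ is a function on $E_{\rho_0}$. We regard $\psi$ as a 2-form with values in the bundle $\mathfrak{sp}(n)$. Its exterior covariant derivative $d^\nabla\psi$ is taken with the Levi-Civita connection of $g$.

\begin{lemma}\label{l:bianchi}
We have $|d^\nabla\psi|\le\varepsilon(\rho)|a|$ on $E_\rho$, where $\varepsilon(\rho)\to0$ as $\rho\to\infty$.
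\end{lemma}

\begin{proof}
Since $\Hess r$ is bounded, each vector $v\in TE_{\rho_0}$ has a lift $Y\in T\Sigma$ with $|Y|\le C|v|$. On $P$ we have $dW=(\nabla W)(\vartheta)-\omega\cdot W$, and similarly for $\hat W$. Using $\Omega^*\hat\vartheta=\vartheta+a_\fp$ and $\Omega^*\hat\omega=\omega+a_\fk$, we compute
\begin{multline*}
\nabla_v\psi=d\psi(Y)+\omega(Y)\cdot\psi\\
=\big((\hat\nabla\hat W)\circ\Omega-\nabla W\big)(\vartheta(Y))+\big((\hat\nabla\hat W)\circ\Omega\big)(a_\fp(Y))-a_\fk(Y)\cdot(\hat W\circ\Omega).
\end{multline*}
Both $\hat\nabla\hat W$ and $\nabla W$ take values in the linear subspace of $\fp^*\otimes\mathcal W$ defined by the second Bianchi identity. So the first term does not contribute to $d^\nabla\psi$. The other two are bounded by $C|a||v|$ times the value of $|\hat W|+|\hat\nabla\hat W|$ at $\Omega(p)$, which tends to zero by \eqref{e:close}.
\end{proof}

The large part $R_0$ of the curvature is absent from this computation because it is the same $K$-invariant tensor for both metrics.

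\subsection{The stress-energy tensor}
The next estimate requires no boundary condition on $\{r=\rho\}$.

\begin{lemma}\label{l:stress}
Let $\psi$ be a $C^1$ section of $P\times_K\mathcal W$ with $|\psi|=O(e^{-Qr})$. For all large $\rho$,
\[
\int_{E_\rho}|\psi|^2\le C(n)\int_{E_\rho}|\psi||d^\nabla\psi|.
\]
\end{lemma}

\begin{proof}
We use the norm $|\psi|^2=\sum_{i<j}|\psi(e_i,e_j)|^2$ and define
\[
T(u,v)=\langle u\lrcorner\psi,v\lrcorner\psi\rangle,\qquad S=\tfrac12|\psi|^2g-T.
\]
As for every 2-form with values in a Riemannian vector bundle,
\[
(\dv S)(u)=\langle u\lrcorner d^\nabla\psi,\psi\rangle+\langle\delta^\nabla\psi,u\lrcorner\psi\rangle.
\]
The tensors $\nabla_v\psi$ are Ricci flat algebraic curvature tensors. Hence, as in the contracted Bianchi identity, $\delta^\nabla\psi$ is a trace of $d^\nabla\psi$. It follows that
\begin{equation}\label{e:divS}
|\dv S|\le C(n)|\psi||d^\nabla\psi|.
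\end{equation}

The tensor $T$ is non-negative and has trace $2|\psi|^2$. By \eqref{e:Jinv} it is invariant under $J_1,J_2,J_3$, so each of its eigenvalues has multiplicity at least four. Therefore $T\le\frac12|\psi|^2g$, that is,
\begin{equation}\label{e:pos}
S\ge0.
\end{equation}
The tensor $S$ is also $J_s$-invariant, so $S(\nabla r,\nabla r)\le\frac14\tr S$, and $\tr S=2(n-1)|\psi|^2$. Far out $\Hess r\ge\frac12(g-dr^2)$. Since $n\ge2$, we obtain
\begin{equation}\label{e:SH}
\langle S,\Hess r\rangle\ge\tfrac38\tr S\ge\tfrac34|\psi|^2.
\end{equation}

The divergence theorem for the vector field $S(\nabla r)$ gives
\[
\int_{r=\rho}S(\nabla r,\nabla r)+\int_{\rho\le r\le t}\langle S,\Hess r\rangle=\int_{r=t}S(\nabla r,\nabla r)-\int_{\rho\le r\le t}(\dv S)(\nabla r).
\]
The first integral is non-negative by \eqref{e:pos}. By Lemma \ref{l:end} the area of $\{r=t\}$ is $O(e^{(Q+1)t})$, while $|\psi|^2=O(e^{-2Qt})$ there. So the integral over $\{r=t\}$ tends to zero as $t\to\infty$. The lemma follows from \eqref{e:divS} and \eqref{e:SH}.
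\end{proof}

\subsection{Proof of Proposition \ref{p:rigid}}
\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(E_\rho)$. The bound $|\psi|\le Ce^{-Qr}$ shows that $\|\psi\|$ is finite. For large $\rho$ we have $\Delta r\ge9$ on $E_\rho$. The time $s$ map of the flow of $\nabla r$ then embeds $E_\rho$ into itself with Jacobian at least $e^{9s}$, so $\|\psi\circ\Phi_s\|\le e^{-9s/2}\|\psi\|$. Since $2\lambda=4.2<9/2$, estimate \eqref{e:transport} and Minkowski's inequality give
\[
\|a\|\le C\|\psi\|,
\]
with $C$ independent of $\rho$. Lemmas \ref{l:bianchi} and \ref{l:stress} now yield
\[
\|\psi\|^2\le C\varepsilon(\rho)\|\psi\|\,\|a\|\le C\varepsilon(\rho)\|\psi\|^2.
\]
Thus $\psi=0$ on $E_\rho$ for large $\rho$, and $a=0$ there by \eqref{e:transport}.

The equivariant map $\Omega$ covers a $C^1$ map $\Psi_0$ on $E_\rho$. If $Y\in T\Sigma$ is a lift of $v$, then
\[
|d\Psi_0v|_{\hat g}=|\hat\vartheta(d\Omega\, Y)|=|\vartheta(Y)|=|v|_g.
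\]
So $\Psi_0$ is a local isometry, and it is smooth by the Myers--Steenrod theorem. The bound on its displacement follows from Lemma \ref{l:wave}.
\end{proof}

\section{Quasi-isometric rigidity}

\subsection{Proof of Theorem \ref{t:main2}}
\begin{proof}
Let $\varphi$ be the immersion of Lemma \ref{l:phi}. By Proposition \ref{p:decay}, the metric $\hat g=\varphi^*g'$ satisfies the assumptions of Proposition \ref{p:rigid}. Hence $\Psi=\varphi\circ\Psi_0$ is a local isometry $E_\rho\to E'$ at bounded distance from $f$. In particular it is proper.

If $\Psi(x)=\Psi(y)$ with $x\ne y$, then $d(x,y)$ is bounded in terms of $f$. Far out, a shortest geodesic from $x$ to $y$ is then mapped to a geodesic loop of bounded length. Lemma \ref{l:end} excludes this, so $\Psi$ is injective after increasing $\rho$. Let $t$ exceed the maximum of $r'\circ\Psi$ on $\{r=\rho\}$. The image of $\Psi$ meets the connected set $\{r'>t\}$ in a non-empty subset which is open and closed. So the image is a neighborhood of infinity.

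For the uniqueness, let $F$ be an isometry between neighborhoods of infinity in $E$ with bounded displacement. Its limits at infinity are isometries of $\HH$ with bounded displacement, hence trivial. Thus $d(x,F(x))\to0$ at infinity. Let $x$ be far out and let $\gamma$ be a geodesic through $x$ tangent to the level set of $r$. By Lemma \ref{l:end} i), $\gamma$ stays in $E_{r(x)}$ and tends to infinity in both directions. Along it the curvature is negative, and the displacement is small compared with the injectivity radius. So $d(\gamma(t),F(\gamma(t)))$ is a convex function of $t$. It tends to zero as $t\to\pm\infty$, and therefore $F(x)=x$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main1}}
\begin{proof}
By Theorem \ref{t:oneend} of the Appendix, $X$ and $X'$ have single ends $E$ and $E'$, and $\pi_1(E)\to\pi_1(X)$ is onto. The inclusions of the ends are quasi-isometries. Theorem \ref{t:main2} gives an isometric embedding $\Psi:E_\rho\to X'$ at bounded distance from the given map.

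Let $\pi:\tilde X\to X$ and $\pi':\tilde X'\to X'$ be the universal coverings. They are complete, simply connected and real analytic. So a local lift of $\Psi$ extends to an isometry $\tilde\Psi:\tilde X\to\tilde X'$, see \cite[Chapter VI, Section 6]{KN}. The set $\pi^{-1}(E_\rho)$ is connected, and the local isometries $\pi'\circ\tilde\Psi$ and $\Psi\circ\pi$ agree on an open part of it. Hence they agree on all of it. It follows that $\pi'\circ\tilde\Psi$ is invariant under the deck transformations on $\pi^{-1}(E_\rho)$, and then on $\tilde X$.

Thus $\Psi$ extends to a local isometry $X\to X'$, which is a covering since $X$ is complete. The image of $X\setminus E_\rho$ is bounded and $\Psi$ is injective on $E_\rho$, so the covering has one sheet. The uniqueness follows from that in Theorem \ref{t:main2}.
\end{proof}

\section{Compact qc manifolds and qc hypersurfaces}

Let $M$ be a compact qc manifold of dimension $4n-1$. Its horizontal distribution is locally the kernel of a triple $(\eta_1,\eta_2,\eta_3)$, with a compatible horizontal metric $\gamma$. We write $\eta^2=\sum_s\eta_s^2$ and denote the Carnot--Carath\'eodory distance by $d_{cc}$.

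A quaternionic K\"ahler metric with conformal infinity $M$ is asymptotic, together with its first two derivatives, to
\begin{equation}\label{e:model}
dt^2+e^{2t}\gamma+e^{4t}\eta^2,\qquad t\to\infty,
\end{equation}
for a suitable choice of $\eta$. Its curvature tends to $R_0$, and the level sets of $t$ are strictly convex for large $t$, see \cite{Biq1}. Taking for $r$ the distance from one of these level sets, we obtain an end in the sense of Definition \ref{d:end}.

\begin{lemma}\label{l:qs}
The cylinders over $M$ and $M'$ with the metrics \eqref{e:model}, $t\ge0$, are quasi-isometric if and only if $(M,d_{cc})$ and $(M',d'_{cc})$ are quasisymmetrically homeomorphic.
\end{lemma}

\begin{proof}
Two points of the level $t$ with $d_{cc}\le e^{-t}$ are at distance at most $1$. Conversely, by the ball-box theorem, a ball of radius $R$ centered on this level projects into a Carnot--Carath\'eodory ball of radius $C_Re^{-t}$. Hence the cylinder is quasi-isometric to the hyperbolic approximation of $(M,d_{cc})$. This is the graph whose vertices are nets of $M$ at geometrically decreasing scales, with nearby vertices of equal or consecutive scales joined by edges. Two compact connected metric spaces have quasi-isometric hyperbolic approximations exactly when they are quasisymmetrically homeomorphic, see \cite{BS} and \cite[Chapters 5--7]{BuS}.
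\end{proof}

We finish with the proof of Theorem \ref{t:main3}.

\begin{proof}
Part a) follows from Lemma \ref{l:qs} and Theorem \ref{t:main2}.

In part b) one implication is obvious. For the other, recall that the calibrated structure of a qc hypersurface is qc-Einstein \cite{IMV1}. For compact $M$ its qc-scalar curvature is positive. This is \cite[Theorem 1.1]{IMV2} if $M$ is not totally umbilical, and in the umbilical case the induced structure is 3-Sasakian up to scale. After a homothety we may therefore assume that $\gamma+\eta^2$ is locally 3-Sasakian. Then
\begin{equation}\label{e:cone}
g=dr^2+\sinh^2r\,\big(\gamma+\cosh^2r\,\eta^2\big)
\end{equation}
is a quaternionic K\"ahler metric on $X=(0,\infty)\times M$, see \cite{AFISUV}. For the sphere it is the metric of $\HH$ in polar coordinates. By O'Neill's formulas, its curvature differs from that in the spherical case only by the horizontal $(0,4)$-tensor $\sinh^2r\,W^{qc}$, where $W^{qc}$ is the qc-conformal curvature of $M$. Thus
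\begin{equation}\label{e:Wcone}
|W|=\frac{|W^{qc}|}{\sinh^2r}.
\end{equation}
The non-zero eigenvalues of $\Hess r$ are $\coth r$ and $2\coth2r$. We define $X'$ in the same way. Near infinity \eqref{e:cone} is bi-Lipschitz to \eqref{e:model}. If $M$ and $M'$ are quasisymmetrically homeomorphic, Lemma \ref{l:qs} and Theorem \ref{t:main2} give an isometry $\Psi$ between neighborhoods of infinity in $X$ and $X'$.

Suppose first that $W^{qc}(y)\ne0$ for some $y\in M$. For large $r_1$ let $c(s)=(r_1-s,y)$, and let $\bar c$ be the maximal geodesic of $X'$ which continues $\Psi\circ c$. By analyticity, $|W'|^2\circ\bar c=|W|^2\circ c$ wherever both are defined. By \eqref{e:Wcone} this function blows up at $s=r_1$. So $\bar c$ is incomplete, and $u=r'\circ\bar c$ tends to zero in finite time. The Hessian of $r'$ gives $u\ddot u\ge1-\dot u^2$. Hence $u$ is convex and decreasing, and the non-negative function $u^2(1-\dot u^2)$ is non-decreasing. It tends to zero, so it vanishes and $\bar c$ is radial.

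Thus $d\Psi(\nabla r)=\nabla r'$ on an open set, and by analyticity everywhere far out. Comparing the Hessians we get $r'\circ\Psi=r$, so $\Psi(r,y)=(r,F(y))$ for a diffeomorphism $F:M\to M'$. Since \eqref{e:cone} is preserved for all large $r$, we have $F^*\gamma'=\gamma$ and $F^*\eta'^2=\eta^2$. So $F$ is the required equivalence.

If $W^{qc}$ vanishes on $M$, then by \eqref{e:Wcone} it vanishes on $M'$ too. By the Appendix of \cite{IMV2}, $M$ and $M'$ are quotients of the 3-Sasakian sphere by finite subgroups $\Gamma,\Gamma'\subset K$ acting freely. The exterior of a ball in $\HH$ is simply connected, so $\Psi$ lifts and extends to an isometry of $\HH$ which conjugates $\Gamma$ to $\Gamma'$. If the groups are trivial there is nothing to prove. Otherwise the origin is the only fixed point of each of them, so this isometry lies in $K$ and induces the required equivalence.
\end{proof}

\section{Appendix}

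In the proof of Theorem \ref{t:main1} we used the following connectedness property. Results of this kind go back to Corlette's Bochner formula \cite{Co} and to Kong, Li and Zhou \cite{KLZ}. We include a proof of the form that we need.

\begin{thrm}\label{t:oneend}
A complete asymptotically hyperbolic quaternionic K\"ahler manifold $X$ of dimension $4n\ge8$ has exactly one end $E$, and $\pi_1(E)\to\pi_1(X)$ is onto.
\end{thrm}

\begin{proof}
We first show that a closed and coclosed $L^2$ 1-form $\alpha$ vanishes on any complete quaternionic K\"ahler manifold with our normalization. The tensor $\nabla\alpha$ is symmetric and trace-free, and $\dv\nabla\alpha=-4(n+2)\alpha$. Let
\[
\sigma=\nabla\alpha+\sum_s(\nabla\alpha)(J_s\cdot,J_s\cdot),
\]
so that $\langle\sigma,\nabla\alpha\rangle=\frac14|\sigma|^2$. The tensor $\sum_sJ_s\otimes J_s$ is parallel. By the Ricci identity and \eqref{e:RJ},
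\[
\sum_{i,s}(\nabla^2_{e_i,J_se_i}\alpha)(J_sv)=\frac12\sum_{i,s}\langle R(e_i,J_se_i)\alpha^\sharp,J_sv\rangle=12n\,\alpha(v).
\]
Hence $\dv\sigma=8(n-1)\alpha$. For a compactly supported function $\chi$ we obtain
\[
\int\chi^2\Big(\frac14|\sigma|^2+8(n-1)|\alpha|^2\Big)=-2\int\chi\,\sigma(\alpha^\sharp,\nabla\chi)\le\frac14\int\chi^2|\sigma|^2+4\int|\nabla\chi|^2|\alpha|^2.
\]
By completeness we can let $\chi\to1$ with $\sup|\nabla\chi|\to0$, and $\alpha=0$.

Now let $E$ be an end of $X$, and shrink all the ends so that $\Delta r\ge1$ on them. Let $\bar X\to X$ be the covering defined by the image of $\pi_1(E)$. It contains an isometric copy $E_1$ of $E$. If the theorem fails, the preimage of the union of the ends has a second component $E_2$. Both $E_1$ and $E_2$ have infinite volume. For $v\in C_c^\infty(\bar X)$ the integral of $\dv(v^2\nabla r)$ over $E_i$ is non-positive, which gives
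\begin{equation}\label{e:hardy}
\int_{E_i}v^2\le4\int_{E_i}|dv|^2,\qquad i=1,2.
\end{equation}

Let $u$ be a smooth function which vanishes outside $E_1$ and equals $1$ near infinity in $E_1$. Then $du$ has compact support. Its component orthogonal in $L^2$ to $dC_c^\infty(\bar X)$ is closed and coclosed, hence zero. So $dv_j\to du$ in $L^2$ for some $v_j\in C_c^\infty(\bar X)$. By \eqref{e:hardy} and the local Poincar\'e inequality, the $v_j$ converge in $L^2_{loc}$ to $u+c$ for a constant $c$, and $u+c$ is square integrable on $E_1$ and on $E_2$. This forces both $c=-1$ and $c=0$, a contradiction.
\end{proof}

\end{document}
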